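\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{qn}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\til}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
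\newcommand{\dv}{\operatorname{div}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Hyperbolic extensions of surface groups are CAT$(-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Gromov-hyperbolic extension of a closed surface group acts geometrically on a CAT$(-1)$ space. In particular, a surface bundle over a finite graph with hyperbolic fundamental group is homotopy equivalent to a compact negatively curved manifold with convex boundary. We first show that every convex cocompact subgroup of the mapping class group acts cocompactly on a Weil-Petersson convex subset of Teichm\"uller space. We then give the universal curve over this subset a metric of negative sectional curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec-intro}

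Let $S$ be a closed orientable surface of genus $\mathsf g\geq 2$, and let $E$ be an $S$-bundle over a finite graph such that $\Gamma=\pi_1(E)$ is Gromov hyperbolic. If the graph is a circle, then $E$ is a hyperbolic 3-manifold by Thurston's theorem \cite{thurston}, and this structure is the first step towards cubulating $\Gamma$ \cite{km,bw,agol}. For other graphs, the hyperbolicity of $\Gamma$ is a coarse fact, detected by the flaring condition of Bestvina-Feighn \cite{BF}. The lack of a counterpart to Thurston's theorem is identified in \cite{mms} as a basic obstacle to understanding these groups, and cubulations are constructed there for special monodromies. Mj-Nag \cite{mn} get around the obstacle by drilling curves out of fibers, which changes the group. This leaves the following question.

\begin{qn}\label{qn-main}
Let $1\to\pi_1(S)\to\Gamma\to Q\to1$ be an exact sequence with $\Gamma$ hyperbolic. Does $\Gamma$ act geometrically on a CAT$(-1)$ space?
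\end{qn}

This is the case, for extensions of surface groups, of Gromov's question on realizing hyperbolic groups by negatively curved spaces \cite{gromov}. We answer it affirmatively, with no hypothesis on $Q$ or on the monodromy. The spaces we obtain are smooth.

\begin{defn}\label{def-model}
A \emph{negatively curved model} for a group is a metrically complete, simply connected Riemannian manifold with strictly convex boundary and sectional curvature at most $-1$, on which the group acts properly and cocompactly by isometries.
\end{defn}

Such a manifold is locally CAT$(-1)$, and hence CAT$(-1)$ \cite[II.1A.6, II.4.1]{bh}. Our main theorem is the following (see Theorem~\ref{thm-main}).

\begin{theorem}\label{thm-main-intro}
Let $1\to\pi_1(S)\to\Gamma\to Q\to1$ be an exact sequence with $\Gamma$ hyperbolic. Then $\Gamma$ has a negatively curved model of dimension $6\mathsf g-4$. In particular, $\Gamma$ is a CAT$(-1)$ group.
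\end{theorem}

When $\Gamma$ is torsion-free, the quotient of the model is a compact negatively curved manifold with convex boundary. Thus the following are homotopy equivalent to such manifolds whenever their fundamental groups are hyperbolic:
\begin{enumerate}
\item $S$-bundles over finite graphs, that is, the bundles $E$ above,
\item $S$-bundles over closed aspherical manifolds, and in particular over surfaces of positive genus.
\end{enumerate}
To our knowledge, it was not known even for free $Q$ that $\Gamma$ always acts geometrically on a CAT$(0)$ space.

By Farb-Mosher \cite{fm}, the image of $Q$ in the mapping class group is convex cocompact. This means that an orbit in the Teichm\"uller space $\TT$ is quasiconvex for the Teichm\"uller metric. The first half of the proof turns this coarse property into genuine convexity for the Weil-Petersson metric (see Theorem~\ref{thm-core}).

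\begin{theorem}\label{thm-core-intro}
Let $Q$ be a convex cocompact subgroup of the mapping class group of $S$. Then every compact subset of $\TT$ lies in a closed, $Q$-invariant, Weil-Petersson convex set $\CC\subset\TT$ such that $\CC/Q$ is compact and $\partial\CC$ is smooth and strictly convex. In particular, $Q$ is a CAT$(-1)$ group.
\end{theorem}

Brock-Masur-Minsky \cite{bmm} showed that Weil-Petersson and Teichm\"uller geodesics of bounded geometry fellow travel. Convex hulls are harder to control than geodesics. Anderson's construction of convex sets \cite{anderson} needs a complete metric of pinched curvature, and the Weil-Petersson metric is neither complete nor pinched. Geodesic length functions are convex by Wolpert \cite{wolpert-nielsen}, but they are unbounded on the orbit. We use logarithms of cross-ratios instead. Suitable ones are bounded above on the orbit, and where they are positive their Hessians are bounded below uniformly over all of $\TT$ (Proposition~\ref{prop-hess}). A small correction then makes them convex where it matters.

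The second half of the proof takes place on the universal curve $\VV\to\TT$. We give the fibers their hyperbolic metrics, stretch the Weil-Petersson metric on the base by a large constant, and add a bounded correction in the horizontal directions. Over $\CC$, the result has negative sectional curvature (Theorem~\ref{thm-curv}). A warping factor makes the boundary convex.

Several ingredients come from earlier work. The correction is the function that appears in Wolpert's formula for the curvature of the vertical line bundle of $\VV$ \cite{wolpert-chern}. Metrics of the same general shape were used by Liu \cite{liu} and To-Yeung \cite{ty} to obtain negative \emph{holomorphic} sectional and bisectional curvature on families of curves. The expansion \eqref{eq-wolf} below is due to Wolf \cite{wolf-harmonic}, and our second variation computation follows his formula for the Hessian of length \cite{wolf-hessian}.

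Theorem~\ref{thm-main-intro} is a hyperbolization theorem in variable curvature. It does not produce metrics of constant curvature, and we make no claim about cubulability or linearity of $\Gamma$.

\section{Extensions, the universal curve, currents}\label{sec-prel}

Let $H=\pi_1(S)$, and let $\Mod(S)=\Out(H)$ be the extended mapping class group. The letter $C$ denotes a positive constant that may change from line to line.

Since $H$ has trivial center, an extension
\begin{equation}\label{eq-ses}
1\to H\to\Gamma\to Q\to 1
\end{equation}
is determined by its monodromy $Q\to\Mod(S)$. For $Q<\Mod(S)$, we write $\Gamma_Q$ for the extension determined by the inclusion. Let $d_T$ denote the Teichm\"uller metric. A subgroup $Q<\Mod(S)$ is \emph{convex cocompact} if, for some $o\in\TT$, all Teichm\"uller geodesics joining points of $Qo$ lie in a fixed neighborhood of $Qo$. Such a group is finitely generated.

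\begin{theorem}\cite[Theorem 1.2]{fm}\label{thm-fm}
If $\Gamma$ in \eqref{eq-ses} is hyperbolic, then the monodromy has finite kernel and convex cocompact image.
\end{theorem}

\subsection{The Weil-Petersson metric}\label{sec-wp}
We regard $\TT$ as the space of hyperbolic metrics on $S$ modulo diffeomorphisms isotopic to the identity, as in \cite{tromba}. Let $g$ be a hyperbolic metric. A field $A$ of $g$-symmetric endomorphisms is \emph{Codazzi} if $(\nabla_vA)w=(\nabla_wA)v$ for all $v,w$. It is \emph{transverse traceless}, or TT, if it is trace-free and divergence-free. A trace-free field is TT if and only if it is Codazzi, and if and only if $g(A\cdot,\cdot)$ is the real part of a holomorphic quadratic differential. In this case $A^2=a^2\Id$ for a function $a\geq0$.

The space of infinitesimal hyperbolic deformations of $g$ is the $L^2$-orthogonal sum of the Lie derivatives of $g$ and the tensors $2g(A\cdot,\cdot)$ with $A$ TT. So a vector $u\in T_X\TT$ corresponds to a TT field $A_u$ on the surface $X$. The Weil-Petersson metric $h$ is given by
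\[
h(u,u)=\|u\|^2=\int_X a_u^2 .
\]
The same splitting defines a connection on the universal curve $\Pi:\VV\to\TT$, which is the $S$-bundle whose fiber over $X$ is the hyperbolic surface $X$. Parallel transport along a path in $\TT$ yields hyperbolic metrics $g_t$ on $S$ such that $\frac12g_t^{-1}\dot g_t$ is TT for every $t$. The group $\Mod(S)$ acts on $\VV$ and preserves all of this structure.

We use the following facts about $h$ and its distance function $d_{WP}$.
\begin{enumerate}
\item[(W1)] The sectional curvature of $h$ is negative \cite{wolpert-chern,tromba}.
\item[(W2)] The exponential map at any point is a diffeomorphism from its domain onto $\TT$ \cite{wolpert-nielsen}. So two points are joined by a unique geodesic, which depends continuously on them. Together with (W1), this shows that $d_{WP}(o,\cdot)^2$ is smooth, with Hessian at least $2h$.
\item[(W3)] $d_{WP}\leq C\,d_T$ \cite{linch}.
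\item[(W4)] The set of points of $\TT$ at which a given pants decomposition has length at most $L$ has $d_{WP}$-diameter bounded in terms of $S$ and $L$ \cite[Proposition 2.2]{brock}.
\end{enumerate}

For $u\in T_X\TT$, let $c_u$ be the function on $X$ that solves
\begin{equation}\label{eq-c}
\Delta c_u=2c_u-2a_u^2 ,
\end{equation}
where $\Delta=\tr\nabla^2$. It is quadratic in $u$ and smooth in all variables. It is positive for $u\neq0$ by the strong maximum principle, and $\int_Xc_u=\|u\|^2$. We view Hessians of functions on $X$ as endomorphisms. The following identity underlies both halves of the paper.

\begin{lemma}\label{lem-riccati}
Let $g_t$ be obtained by parallel transport along a Weil-Petersson geodesic with velocity $u=u(t)$. Write $A=A_u$, $a=a_u$ and $c=c_u$. Then
\[
\dot A+A^2+\nabla^2c=c\,\Id .
\]
\end{lemma}

\begin{proof}
Put $F=\dot A+\nabla^2c-(c-a^2)\Id$. We show that $F$ is TT and is orthogonal to all TT fields.

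Differentiating the symmetry of $g_tA$ shows that $\dot A$ is symmetric. It is also trace-free, so $F$ is trace-free by \eqref{eq-c}. As $\nabla A$ is totally symmetric, the $t$-derivative of the Christoffel symbols is $D^k_{ij}=\nabla_jA^k_i$, and $D^i_{ik}=0$. Differentiating $\dv A=0$ therefore gives
\[
(\dv\dot A)_j=D^k_{ij}A^i_k=\nabla_j(a^2).
\]
In curvature $-1$ we have $\dv\nabla^2c=d\Delta c-dc=dc-2d(a^2)$. Hence $\dv F=0$.

Both $\nabla^2c$ and multiples of $\Id$ are $L^2$-orthogonal to TT fields, so it remains to treat $\dot A$. Let $E_t$ be a family of TT fields vanishing at the ends of the geodesic. Choose hyperbolic metrics $g_{t,s}$, with fixed endpoints, such that $g_{t,0}=g_t$ and $\partial_sg=2gE$ at $s=0$. Put $A=\frac12g^{-1}\partial_tg$ for all $s$. The integral $\iint\frac12\tr A^2$ over $S$ and $t$ is at least the Weil-Petersson energy of the projected path, with equality at $s=0$. So it is critical at $s=0$. There the area form is stationary in both $s$ and $t$, and $\partial_sA=\dot E+2[A,E]$. Thus
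\[
0=\iint\tr(A\dot E)=-\iint\tr(\dot AE).
\]
Since $E_t$ was arbitrary, $\dot A$ is orthogonal to all TT fields.
\end{proof}

Note that $\ddot g=2g(\dot A+2A^2)$. Pull $g_t$ back by the time $t^2/2$ flow of $\nabla c$, where $c$ is now frozen at $t=0$. By Lemma~\ref{lem-riccati}, the geodesic is then represented by a smooth family of hyperbolic metrics
\begin{equation}\label{eq-wolf}
g_t=g\big(\Id+2tA+t^2(c+a^2)\Id\big)+O(t^3),
\end{equation}
where $g,A,a,c$ are all taken at $t=0$.

\subsection{Currents and extremal length}\label{sec-currents}
A \emph{current} is an $H$-invariant Radon measure on the space of unoriented geodesics of $\til S$, that is, of pairs of distinct points of the circle $\partial H$. The intersection number $i(\mu,\nu)$ is the $(\mu\times\nu)$-mass of the quotient by $H$ of the space of crossing pairs. Each $X\in\TT$ has a Liouville current $L_X$, equal to $dx\,dy/(x-y)^2$ in the upper half-plane model. We put
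\[
\ell_X(\mu)=i(L_X,\mu),\qquad I(X,Y)=i(L_X,L_Y).
\]
We use the following results of Bonahon \cite{bonahon}.
\begin{enumerate}
\item[(C1)] The form $i$ is continuous, $\ell_X$ extends the length of closed geodesics, and the set $\{\ell_X=1\}$ is compact. Hence $i(\mu,\nu)\leq C\ell_X(\mu)\ell_X(\nu)$, where $C$ depends only on the $\Mod(S)$-orbit of $X$.
\item[(C2)] The number $I(X,X)$ does not depend on $X$. A current $\nu$ is a measured lamination if and only if $i(\nu,\nu)=0$.
\item[(C3)] For fixed $Y$, the function $I(\cdot,Y)$ is continuous and proper on $\TT$.
\end{enumerate}
The mass of an open set is a lower semicontinuous function of the current.

Extremal length is a continuous function on measured laminations, positive away from $0$ and homogeneous of degree two. It satisfies $\ell_X(\lambda)^2\leq C\Ext_X(\lambda)$, with $C$ depending only on $S$. For every $\lambda\neq0$ there is a Teichm\"uller ray from $X$ along which $\Ext(\lambda)$ is multiplied by $e^{-2t}$ at time $t$. It depends continuously on $\lambda$, and every Teichm\"uller segment from $X$ begins such a ray \cite{hm,kerckhoff}.

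\begin{lemma}\label{lem-log}
For $o\in\TT$ there exists $C$ such that $d_{WP}(X,qo)\leq C\log(2+I(X,qo))$ for all $X\in\TT$ and $q\in\Mod(S)$.
\end{lemma}

\begin{proof}
We may assume $q=1$. Let $P$ be a pants decomposition whose $X$-length is bounded by the Bers constant. Its curves have collars of definite width in $X$ \cite{buser}, so $i(P,\mu)\leq C\ell_X(\mu)$ for every current $\mu$. Taking $\mu=L_o$ gives $\ell_o(P)\leq C\,I(X,o)$. By compactness of projective measured lamination space, $\Ext_o(P)\leq C\,I(X,o)^2$. So the Teichm\"uller ray from $o$ associated with $P$ reaches a point $Y$ with $\Ext_Y(P)\leq1$ within time $C\log(2+I(X,o))$. Now $P$ has bounded length in both $X$ and $Y$, and the lemma follows from (W3) and (W4).
\end{proof}

\section{Shears along Weil-Petersson geodesics}\label{sec-shear}

Fix a primitive element of $H$ whose closed geodesic is not simple. Let $\EE\subset\partial H$ be the $H$-orbit of its attracting fixed point. It is a dense subset.

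\begin{defn}\label{def-box}
Let $\xi_1,\xi_2,\xi_3,\xi_4\in\partial H$ be distinct points in cyclic order. The \emph{box} with these \emph{corners} is the open set $B$ of geodesics with one endpoint in $(\xi_1,\xi_2)$ and the other in $(\xi_3,\xi_4)$. It is \emph{admissible} if its corners lie in $\EE$. The \emph{shear} of $B$ is the function $\sigma_B:\TT\to\R$ defined by
\begin{equation}\label{eq-shear}
L_X(B)=\log\big(1+e^{\sigma_B(X)}\big).
\end{equation}
\end{defn}

Place the corners at $\infty,-r,0,s$ in the upper half-plane model of $\til X$. Then $\sigma_B(X)=\log(s/r)$. This is the logarithm of a cross-ratio, so it is smooth on $\TT$ \cite{ab}. For three distinct points of $\partial H$, call the orthogonal projection of the second to the geodesic joining the other two the \emph{foot} of the triple. When $\sigma_B(X)>0$, it is the distance in $\til X$ between the feet of $(\xi_1,\xi_2,\xi_3)$ and $(\xi_1,\xi_4,\xi_3)$. This section proves the following.

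\begin{prop}\label{prop-hess}
For every admissible box $B$ there exists $K_B$ such that $\Hess\sigma_B\geq-K_B\,h$ at every point of $\TT$ where $\sigma_B>0$.
\end{prop}

The point is that $K_B$ does not deteriorate in the thin part of $\TT$. In Sections~\ref{sec-secondvar} and~\ref{sec-feet} we fix $u\in T_X\TT$, and represent the geodesic with velocity $u$ by the metrics \eqref{eq-wolf}, lifted to $\til S$. Inner products and covariant derivatives refer to $g=g_0$ unless marked otherwise. Dots denote $t$-derivatives at $t=0$, and the constants $C$ in these two subsections are universal.

\subsection{Second variation of distance}\label{sec-secondvar}
For a smooth path $p_t$ in $\til S$, put
\[
\acc(p)=\nabla_t\dot p+2A\dot p\qquad\text{at } t=0 .
\]

\begin{lemma}\label{lem-secondvar}
Let $p_t,\hat p_t$ be smooth paths with $p_0\neq\hat p_0$. Then
\[
\frac{d^2}{dt^2}\Big|_{t=0}d_{g_t}(p_t,\hat p_t)\geq-|\acc(p)|-|\acc(\hat p)| .
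\]
\end{lemma}

\begin{proof}
Let $\gamma_t(s)$ be the $g_t$-geodesic from $p_t$ to $\hat p_t$. Parametrize it with constant speed on a fixed interval, so that the speed is one at $t=0$. Put $T=\partial_s\gamma$, $Y=\partial_t\gamma$, $Y'=\nabla_sY$ and $e=g_t(T,T)$. Let $Y^\perp$ be the component of $Y$ normal to $T$. By \eqref{eq-wolf},
\begin{align*}
\tfrac12\dot e&=\langle Y'+AT,T\rangle,\\
\tfrac12\ddot e&=|Y'|^2+\langle\nabla_t\nabla_sY,T\rangle+2\langle(\nabla_YA)T,T\rangle+4\langle AY',T\rangle+c+a^2 .
\end{align*}
Since the curvature is $-1$ and $A$ is Codazzi,
\begin{align*}
\langle\nabla_t\nabla_sY,T\rangle&=\partial_s\langle\nabla_tY,T\rangle+|Y^\perp|^2,\\
\langle(\nabla_YA)T,T\rangle&=\partial_s\langle AY,T\rangle-\langle AY',T\rangle .
\end{align*}
Using $|AT|^2=a^2$, we get
\[
\tfrac12\ddot e=\partial_s\langle\nabla_tY+2AY,T\rangle+|Y'+AT|^2+|Y^\perp|^2+c .
\]
The second derivative of $\sqrt e$ at $t=0$ is $\frac12\ddot e-(\frac12\dot e)^2$. It is therefore at least $\partial_s\langle\nabla_tY+2AY,T\rangle$. Integrating in $s$ proves the lemma.
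\end{proof}

\subsection{The acceleration of a foot}\label{sec-feet}

\begin{lemma}\label{lem-acc}
Let $p_t$ be the foot of a triple $(\xi_1,\xi_2,\xi_3)$ in the metric $g_t$. Let $\gamma_j$ be the unit speed $g$-geodesic ray from $p_0$ to $\xi_j$. Then $p_t$ is smooth near $t=0$, and
\[
|\acc(p)|\leq C\sum_{j=1}^3\int_0^\infty e^{-s}\big(a^2+|dc|\big)(\gamma_j(s))\,ds .
\]
\end{lemma}

\begin{proof}
Let $P_t$ be the positive symmetric endomorphism field with $g_t=g(P_t\cdot,P_t\cdot)$. By \eqref{eq-wolf},
\[
P_t=\Id+tA+\tfrac12t^2c\,\Id+O(t^3).
\]
The isometry $P_t$ carries the Levi-Civita connection $\nabla^t$ of $g_t$ to a metric connection $\nabla+\omega_t\otimes J$, where $J$ is rotation by a right angle and $\omega_t$ is a 1-form. Since $\nabla^t$ is torsion-free,
\[
(\nabla_vP_t)w-(\nabla_wP_t)v+\omega_t(v)JP_tw-\omega_t(w)JP_tv=0 .
\]
As $A$ is Codazzi, this gives $\omega_t=\frac12t^2*dc+O(t^3)$.\\

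\noindent{\bf The direction of an ideal point:}\\
Fix one of the rays $\gamma=\gamma_j$, with endpoint $\xi=\xi_j$ and unit tangent $T$. Let $n$ be the field of $g_t$-unit vectors along $\gamma$ that point to a given ideal point. Then
\begin{equation}\label{eq-busemann}
\nabla^t_Tn=-T+g_t(T,n)\,n ,
\end{equation}
by the formula for the Hessian of a Busemann function. These fields realize all unit initial values, so they are all the unit solutions of \eqref{eq-busemann}. Writing $P_tn=\cos\vartheta\,T+\sin\vartheta\,JT$ turns \eqref{eq-busemann} into
\begin{equation}\label{eq-angle}
\vartheta'=\langle P_tT,T\rangle\sin\vartheta-\langle P_tT,JT\rangle\cos\vartheta-\omega_t(T),
\end{equation}
where the prime denotes $d/ds$.

Since $S$ is compact, each derivative of the right side in $(t,\vartheta)$ is bounded uniformly in $s$. At $t=0$ we have the solution $\vartheta=0$. The linearization there is $\vartheta\mapsto\vartheta'-\vartheta$, which is an isomorphism from $C^1_b[0,\infty)$ to $C^0_b[0,\infty)$. The implicit function theorem gives uniformly small solutions $\vartheta_t$, depending smoothly on $t$ in $C^1_b[0,\infty)$. The $g_t$-Busemann function of the corresponding ideal point decreases at a definite rate along $\gamma$, so that ideal point is $\xi$.

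Put $\alpha=\langle AT,T\rangle$ and $\beta=\langle AT,JT\rangle$, so that $|\alpha|,|\beta|\leq a$. Differentiating \eqref{eq-angle} in $t$ gives
\[
\dot\vartheta'=\dot\vartheta-\beta,\qquad
\ddot\vartheta'=\ddot\vartheta+2\alpha\dot\vartheta-(*dc)(T).
\]
Both $\dot\vartheta$ and $\ddot\vartheta$ are bounded, and hence
\[
\dot\vartheta(s)=\int_s^\infty e^{s-r}\beta(r)\,dr,\qquad
\ddot\vartheta(0)=\int_0^\infty e^{-s}\big((*dc)(T)-2\alpha\dot\vartheta\big)\,ds .
\]
Let $b(s)=e^{-s/2}a(\gamma(s))$. Then $\dot\vartheta(0)^2\leq\int b^2$ by the Cauchy-Schwarz inequality. Also,
\[
\int_0^\infty e^{-s}|\alpha\dot\vartheta|\,ds\leq\iint_{0<s<r}e^{-(r-s)/2}\,b(s)b(r)\,dr\,ds\leq2\int_0^\infty b^2 .
\]
Therefore
\begin{equation}\label{eq-anglebound}
\dot\vartheta(0)^2+|\ddot\vartheta(0)|\leq5\int_0^\infty e^{-s}\big(a^2+|dc|\big)(\gamma(s))\,ds .
\end{equation}

\noindent{\bf From directions to the foot:}\\
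The three rays leave $p_0$ in a fixed configuration: two are opposite and the third is perpendicular to them. Let $\Xi_t\in T_{p_0}\til S$ be defined by $p_t=\exp^{g_t}_{p_0}(P_t^{-1}\Xi_t)$. In the frame given by the rays, $\Xi_t$ is a universal smooth function of the three angles $\vartheta_t(0)$, and it vanishes when they do. So $p_t$ is smooth, and $|\ddot\Xi|$ is at most $C$ times the sum of the three left sides of \eqref{eq-anglebound}. Finally,
\[
P_t^{-1}\Xi_t=t\dot\Xi+\tfrac12t^2(\ddot\Xi-2A\dot\Xi)+O(t^3),
\]
and the exponential maps of $g_t$ and $g$ differ by $O(t^3)$ on vectors of size $O(t)$. Hence $\dot p=\dot\Xi$ and $\acc(p)=\ddot\Xi$.
\end{proof}

For $z$ in $X$ or $\til X$, put $\iota(z)=\min\{1,\sinh\inj_X(z)\}$. A hyperbolic isometry of translation length $\ell$ displaces a point at distance $r$ from its axis by $\delta$, where
\begin{equation}\label{eq-displacement}
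\sinh(\delta/2)=\sinh(\ell/2)\cosh r .
\end{equation}
It follows that $\log\iota$ is $1$-Lipschitz.

\begin{lemma}\label{lem-integral}
For every unit speed geodesic ray $\gamma$ in $\til X$,
\[
\int_0^\infty e^{-s}\big(a^2+|dc|\big)(\gamma(s))\,ds\leq\frac{C\|u\|^2}{\iota(\gamma(0))}.
\]
\end{lemma}

\begin{proof}
Put $F=a^2+c$, so that $\int_XF=2\|u\|^2$. Let $D(z,r)$ denote a metric disk in $\til X$. The mean value inequality for holomorphic functions gives $\sup_{D(z,1)}a^2\leq C\int_{D(z,2)}a^2$. The interior gradient estimate for \eqref{eq-c} gives $|dc(z)|\leq C\big(\int_{D(z,1)}c+\sup_{D(z,1)}a^2\big)$. So the integral to be estimated is at most
\begin{equation}\label{eq-unfold}
C\int_0^\infty e^{-s}\int_{D(\gamma(s),2)}F\;ds=C\int_XF(z)\Big(\int_0^\infty e^{-s}m(s,z)\,ds\Big)dz ,
\end{equation}
where $m(s,z)$ is the number of lifts of $z$ in $D(\gamma(s),2)$.

We claim that $m(s,z)\leq C/\iota(z)$. The area of $X$ exceeds that of a hyperbolic disk of radius one, so a minimizing geodesic of length one starts at $z$. Along it, $\iota$ is comparable to $\iota(z)$. Thus the unit ball about $z$ in $X$ contains at least $1/(C\iota(z))$ disjoint embedded disks of radius $\iota(z)/C$, and its area is at least $\iota(z)/C$. Each lift of $z$ in $D(\gamma(s),2)$ contributes that much area to $D(\gamma(s),3)$ from its own Dirichlet domain. The claim follows.

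Since $\log\iota$ is $1$-Lipschitz, $m(s,z)=0$ unless $e^{-s}\leq e^2\iota(z)/\iota(\gamma(0))$. So the inner integral on the right of \eqref{eq-unfold} is at most $C/\iota(\gamma(0))$.
\end{proof}

\subsection{Feet stay thick}\label{sec-thick}

\begin{lemma}\label{lem-thick}
For each triple of distinct points of $\EE$ there exists $\iota_0>0$ such that, for every $X\in\TT$, the foot $p$ of the triple in $\til X$ satisfies $\iota(p)\geq\iota_0$.
\end{lemma}

\begin{proof}
Let $f\in H$ represent a simple closed curve. It fixes no point of $\EE$, since the stabilizer of such a point is generated by a non-simple element. Suppose that two points $\xi,\xi'$ of the triple lie in the same component of the complement of the fixed points of $f$ in $\partial H$. Suppose also that $f\xi,\dots,f^n\xi$ lie between $\xi$ and $\xi'$ in that component. We claim that $n<n_0$, where $n_0$ depends only on the triple.

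The claim is topological, so we prove it in one fixed hyperbolic metric. Both ends of the geodesic $\xi\xi'$ are asymptotic to lifts of a closed geodesic that crosses itself transversally. Hence there exist $L,\eta>0$ such that any geodesic that stays within $\eta$ of a subsegment of $\xi\xi'$ of length $L$ crosses one of its own $H$-translates. The axis of $f$ crosses none of its translates. So $\xi\xi'$ stays within $\eta$ of this axis for length at most $L$. The projections of $\xi$ and $\xi'$ to the axis are therefore at most $L+C(\eta)$ apart. They are also at least $n$ times the systole apart, which proves the claim.

Now suppose that $\iota(p)$ is very small in $X$. Then a primitive element $f\in H$ displaces $p$ by a very small amount $\delta$, and $f$ is simple by the collar lemma \cite{buser}. By \eqref{eq-displacement}, $f$ is the time one map of a Killing field whose value and derivative at $p$ have size $O(\delta)$. So $f$ moves each point of the visual circle at $p$ by $O(\delta)$. Two points $\xi,\xi'$ of the triple lie on the same side of the axis of $f$, and their visual distance from $p$ is at least $\pi/2$. Replace $f$ by its inverse if necessary, so that it moves $\xi$ towards $\xi'$. If $\delta$ is small compared with $1/n_0$, then $f\xi,\dots,f^{n_0}\xi$ lie between $\xi$ and $\xi'$. This contradicts the claim.
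\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-hess}]
Let $\sigma_B(X)>0$ and $u\in T_X\TT$. Near $t=0$, the shear along the geodesic with velocity $u$ is $d_{g_t}(p_t,\hat p_t)$, where $p_t,\hat p_t$ are the feet of two triples in $\EE$. Lemmas~\ref{lem-secondvar}, \ref{lem-acc} and~\ref{lem-integral} give
\[
\Hess\sigma_B(u,u)\geq-C\big(\iota(p_0)^{-1}+\iota(\hat p_0)^{-1}\big)\|u\|^2 .
\]
By Lemma~\ref{lem-thick}, the coefficient is bounded independently of $X$.
\end{proof}

\section{A Weil-Petersson convex core}\label{sec-core}

Let $Q<\Mod(S)$ be convex cocompact, with quasiconvex orbit $Qo$. In this section, constants may depend on $Q$, on $o$ and on the boxes involved, but on nothing else. Put
\[
N(X)=\min_{q\in Q}I(X,qo).
\]
By (C3), the minimum is attained, and each sublevel set of $N$ is contained in the union of the $Q$-translates of a compact set.

\subsection{Transverse boxes}\label{sec-transverse}
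For $q\in Q$ with $qo\neq o$, let $\lambda_q$ be the measured lamination associated with the Teichm\"uller segment $[o,qo]$, normalized so that
\[
\Ext_o(\lambda_q)=1,\qquad\Ext_{qo}(\lambda_q)=e^{-2d_T(o,qo)} .
\]
Let $\Lambda$ be the compact set of accumulation points of $\lambda_q$ as $q$ leaves every finite set. For $\lambda\in\Lambda$, the ray from $o$ associated with $\lambda$ is a limit of segments $[o,qo]$, so it stays in a bounded neighborhood of $Qo$. This has two consequences.
\begin{enumerate}
\item[(L1)] We have $\inf_{q\in Q}\ell_{qo}(\lambda)=0$, because $\Ext(\lambda)$ tends to zero along the ray.
\item[(L2)] The ray projects to a compact subset of moduli space. So $\lambda$ is minimal, filling and uniquely ergodic, by Masur's criterion \cite{masur} (see also \cite{fm,kl}). Thus every measured lamination $\nu$ with $i(\nu,\lambda)=0$ is a multiple of $\lambda$.
\end{enumerate}

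\begin{defn}\label{def-transverse}
A box $B$ is \emph{transverse} if there is a box $B'$ such that
\begin{enumerate}
\item every geodesic in the closure of $B$ crosses every geodesic in the closure of $B'$,
\item $\lambda(B')>0$ for all $\lambda\in\Lambda$.
\end{enumerate}
\end{defn}

The Liouville mass of a transverse box decays along the orbit.

\begin{lemma}\label{lem-decay}
If $B$ is transverse, then for all $X\in\TT$ and $q\in Q$,
\[
L_X(B)\leq Ce^{-d_T(o,qo)}\,I(X,qo).
\]
\end{lemma}

\begin{proof}
For each fixed $q$ we have $L_X(B)\leq C\ell_{qo}(L_X)$ by (C1), as $B$ is relatively compact. So we may ignore finitely many $q$. By lower semicontinuity and compactness of $\Lambda$, we may then assume that $\lambda_q(B')\geq1/C$. The product $B\times B'$ is relatively compact in the space of crossing pairs, on which $H$ acts properly. Hence $L_X(B)\lambda_q(B')\leq C\,i(L_X,\lambda_q)$. By (C1),
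\[
i(L_X,\lambda_q)\leq C\ell_{qo}(L_X)\,\ell_{qo}(\lambda_q)\leq C\,I(X,qo)\,e^{-d_T(o,qo)}.\qedhere
\]
\end{proof}

On the other hand, finitely many transverse boxes detect points far from the orbit.

\begin{lemma}\label{lem-enough}
There is a finite set $\BB$ of admissible transverse boxes such that, for all $X\in\TT$,
\[
N(X)\leq C\Big(1+\sup_{q\in Q,\;B\in\BB}L_{qX}(B)\Big).
\]
\end{lemma}

\begin{proof}
Let $\KK$ be the compact set of measured laminations $\nu$ such that $\ell_o(\nu)=1$ and $\ell_{qo}(\nu)\geq1$ for all $q\in Q$. Let $\nu\in\KK$. By (L1) and (L2), $i(\nu,\lambda)>0$ for all $\lambda\in\Lambda$.

Let $l$ be a geodesic in the support of $\nu$. Suppose that $l$ crosses no leaf of some $\lambda\in\Lambda$. Then $l$ is a leaf of $\lambda$ or a diagonal of a complementary polygon, so its image in $S$ accumulates on all of $\lambda$. The support of $\nu$ then contains that of $\lambda$, which contradicts $i(\nu,\lambda)>0$. Thus the open set $\OO$ of geodesics crossing $l$ has positive mass for every $\lambda\in\Lambda$.

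The set $\OO$ is an increasing union of boxes with closures in $\OO$. By lower semicontinuity and compactness of $\Lambda$, one of these boxes has positive mass for every $\lambda\in\Lambda$. So every sufficiently small box around $l$ is transverse. Choose an admissible one, $B$. Then $\nu(B)>0$, and $\mu(B)\geq\nu(B)/2$ for all currents $\mu$ near $\nu$. Compactness of $\KK$ now gives a finite set $\BB$, and a neighborhood of $\KK$ in the space of currents on which $\max_{B\in\BB}\mu(B)\geq1/C$.

The inequality to be proved is $Q$-invariant, so we may assume that $N(X)=I(X,o)$. Consider the currents $L_X/N(X)$ for such $X$. By (C1) and (C2), all their accumulation points as $N(X)\to\infty$ lie in $\KK$. Hence $\max_{B\in\BB}L_X(B)\geq N(X)/C$ once $N(X)$ is large enough.
\end{proof}

\subsection{Constructing the core}\label{sec-construct}
We now prove Theorem~\ref{thm-core-intro} in a more precise form. Convexity and Hessians refer to the Weil-Petersson metric.

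\begin{theorem}\label{thm-core}
Let $Q<\Mod(S)$ be convex cocompact, and let $\DD\subset\TT$ be compact and non-empty. There exist a $Q$-invariant convex open set $\Omega\supset\DD$ and a smooth $Q$-invariant function $U:\Omega\to[0,2)$ such that
\begin{enumerate}
\item $U=0$ on $\DD$,
\item $U$ is convex, and $\Hess U$ is positive definite wherever $U>0$,
\item for $0<r<2$, the set $\CC_r=\{U\leq r\}$ is closed in $\TT$ and $\CC_r/Q$ is compact.
\end{enumerate}
In particular, each $\CC_r$ is convex, with smooth strictly convex boundary.
\end{theorem}

\begin{proof}
Since $Q$ is finitely generated, we may enlarge $\DD$ so that $Q\DD$ is connected. Let $\BB$ be as in Lemma~\ref{lem-enough}. By Proposition~\ref{prop-hess}, there is $K>0$ such that $\Hess\sigma_B\geq-Kh$ on $\{\sigma_B>0\}$ for all $B\in\BB$. Lemma~\ref{lem-decay}, applied to $qX$, gives
\begin{equation}\label{eq-locfin}
L_{qX}(B)\leq Ce^{-d_T(o,qo)}I(X,o).
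\end{equation}
So, for $X$ in a compact set, all but finitely many of the functions $\sigma_B(qX)$ are negative, and together they are bounded above.\\

\noindent{\bf Positive shears occur near the base point:}\\
We claim that there is a constant $C_0$ with the following property. Let $R\geq2$, and suppose that
\begin{equation}\label{eq-allbounded}
\sigma_B(qX)\leq R\quad\text{for all }q\in Q,\ B\in\BB .
\end{equation}
Then $N(X)\leq C_0R$. If, in addition, $\sigma_B(X)\geq0$ for some $B\in\BB$, then $d_{WP}(o,X)<C_0\log R$.

The first assertion follows from Lemma~\ref{lem-enough} and \eqref{eq-shear}. For the second, choose $q$ with $I(X,qo)=N(X)\leq CR$. By Lemma~\ref{lem-decay},
\[
\log2\leq L_X(B)\leq CR\,e^{-d_T(o,qo)} .
\]
Hence $d_{WP}(o,qo)\leq C\log R$ by (W3). Also $d_{WP}(qo,X)\leq C\log R$ by Lemma~\ref{lem-log}. This proves the claim.\\

\noindent{\bf Correcting the shears:}\\
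Put $D=C_0\log R$. Fix $R$ so large that $2KD^2<R/4$, and that $\sigma_B(qX)<R/4$ for all $X\in\DD$, $q\in Q$ and $B\in\BB$. Choose a smooth function $\eta:[0,\infty)\to[0,2D^2]$ with $\eta(s)=s$ for $s\leq D^2$, and set
\[
f_B(X)=\sigma_B(X)+K\,\eta\big(d_{WP}(o,X)^2\big).
\]
Thus $\sigma_B\leq f_B<\sigma_B+R/4$. Choose a smooth convex function $\psi:\R\to[0,\infty)$ that vanishes exactly on $(-\infty,R/2]$ and satisfies $\psi(R)=2$. Define
\[
U(X)=\sum_{q\in Q}\sum_{B\in\BB}\psi\big(f_B(qX)\big).
\]
The sum is locally finite by \eqref{eq-locfin}. So $U$ is a smooth $Q$-invariant function on $\TT$, and it vanishes on $Q\DD$.

Suppose that $U(X)<2$. Then \eqref{eq-allbounded} holds for $X$, and therefore for every $qX$. A term with $f_B(qX)\leq R/2$ vanishes at $X$ together with its first two derivatives. If $f_B(qX)>R/2$, then $\sigma_B(qX)>0$, so $d_{WP}(o,qX)<D$ by the claim. Near $qX$ we then have $f_B=\sigma_B+K\,d_{WP}(o,\cdot)^2$, and (W2) gives
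\[
\Hess f_B\geq-Kh+2Kh=Kh .
\]
As $\psi'>0$ on $(R/2,\infty)$, such a term has positive definite Hessian at $X$. This proves (2) on all of $\{U<2\}$.\\

\noindent{\bf Convexity and cocompactness:}\\
Let $\Omega$ be the component of $\{U<2\}$ containing $Q\DD$. It is $Q$-invariant. Let $X_s$, $0\leq s\leq1$, be a path in $\Omega$, and put $m=\max_sU(X_s)<2$. By (W2), the set of $s$ for which the geodesic $[X_0,X_s]$ lies in $\Omega$ is open. On each such geodesic $U$ is convex, and so $U\leq m$. Hence this set of $s$ is also closed, and $\Omega$ is convex.

Since $U=2$ on the frontier of $\Omega$, the set $\CC_r=\Omega\cap\{U\leq r\}$ is closed in $\TT$. By the claim it lies in $\{N\leq C_0R\}$, which proves (3). Finally, a convex function on $\Omega$ with minimum zero has no critical point at which it is positive. So $\partial\CC_r$ is smooth, and it is strictly convex by (2).
\end{proof}

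By (W1) and compactness, the curvature on $\CC_1$ has a negative upper bound. After rescaling, $\CC_1$ is a negatively curved model for $Q$. This completes the proof of Theorem~\ref{thm-core-intro}.

\section{Negative curvature}\label{sec-curv}

\subsection{Stretching the base}\label{sec-stretch}
Let $\Pi:V\to W$ be a smooth bundle of closed surfaces over a Riemannian manifold $(W,h)$. Suppose that it comes with
\begin{enumerate}
\item a connection and a smoothly varying metric $g$ on the fibers,
\item for each $u\in TW$, a function $c_u$ on the corresponding fiber, quadratic in $u$ and smooth in all variables.
\end{enumerate}
For a tangent vector of $V$ with projection $u$ and vertical part $v$, put
\begin{equation}\label{eq-metric}
G_\ep(u,v)=\ep^{-2}h(u,u)+2c_u+g(v,v).
\end{equation}
Parallel transport along the geodesic with initial velocity $u$ gives metrics $g_t$ on one fiber, and we put $A(t)=\frac12g_t^{-1}\dot g_t$. Define symmetric endomorphism fields of that fiber by
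\[
A_u=A(0),\qquad\Theta_u=\dot A(0)+A_u^2+\nabla^2c_u .
\]

\begin{prop}\label{prop-stretch}
Let a group act on the bundle, preserving all these data, and let $Z\subset V$ be a closed invariant set on which it acts cocompactly. Suppose that $h$ and the fibers have negative curvature, that every $A_u$ is Codazzi, and that $\Theta_u$ is positive definite on $Z$ for all $u\neq0$. Then the following hold.
\begin{enumerate}
\item For all small $\ep$, the metric $G_\ep$ has negative sectional curvature at every point of $Z$.
\item Let $U$ be an invariant smooth function on $W$. Let $Z'\subset Z$ be a closed invariant set on which $\Hess U$ and $A_{\nabla U}$ are positive definite. Then, for all small $\ep$, the $G_\ep$-Hessian of $U\circ\Pi$ is positive definite on $Z'$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $z\in Z$. Take $h$-normal coordinates $t^a$ at $\Pi(z)$, and trivialize the bundle by parallel transport along radial geodesics. Take $g$-normal coordinates $x^i$ at $z$ on the central fiber. Latin indices $a,b,d,e$ refer to the base and $i,j,k,l$ to the fiber. We write $A_a$ for $A_{\partial/\partial t^a}$, and $c_{ab}$ for the coefficients of $u\mapsto c_u$.

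The horizontal lift of $\partial/\partial t^a$ is $\partial/\partial t^a+\zeta_a$, with $\zeta_a$ vertical and $\sum_at^a\zeta_a=0$. Hence $\zeta_a=\sum_bt^bF_{ab}(x)+O(|t|^2)$, where $F_{ab}=-F_{ba}$. Substitute $t=\ep y$. In the coordinates $(x,y)$, summing over repeated indices,
\begin{align*}
G_{ab}&=\delta_{ab}+\ep^2\big(h^{(2)}_{ab}(y)+2c_{ab}(x)\big)+O(\ep^3),\\
G_{ai}&=-\ep^2y^b(F_{ab})_i(x)+O(\ep^3),\\
G_{ij}&=g_{ij}(x)+2\ep\,y^a(A_a)_{ij}(x)+\tfrac12\ep^2y^ay^b\,\frac{\partial^2g_{ij}}{\partial t^a\partial t^b}(x)+O(\ep^3).
\end{align*}
Here $h^{(2)}$ is the quadratic term in the Taylor series of $h$, and the functions of $x$ are evaluated at $t=0$. The error terms are $O(\ep^3)$ in the $C^2$ norm, uniformly in $z$ by cocompactness.

At the origin, $G_\ep$ is the identity matrix up to $O(\ep^2)$. Its Christoffel symbols of the first kind there are
\begin{equation}\label{eq-christoffel}
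[ai,j]=\ep(A_a)_{ij}+O(\ep^2),\qquad[ij,a]=-\ep(A_a)_{ij}+O(\ep^2),
\end{equation}
and those of the other types are $O(\ep^2)$. We use the formula
\begin{align*}
\Rm_{\alpha\beta\gamma\delta}={}&\tfrac12\big(\partial_\beta\partial_\gamma G_{\alpha\delta}+\partial_\alpha\partial_\delta G_{\beta\gamma}-\partial_\alpha\partial_\gamma G_{\beta\delta}-\partial_\beta\partial_\delta G_{\alpha\gamma}\big)\\
&+G^{\mu\nu}\big([\beta\gamma,\mu][\alpha\delta,\nu]-[\beta\delta,\mu][\alpha\gamma,\nu]\big),
\end{align*}
in which $\Rm_{\alpha\beta\alpha\beta}$ has the sign of the sectional curvature. At the origin it gives
\begin{align*}
\Rm_{ijkl}&=\Rm^g_{ijkl}+O(\ep^2),\\
\Rm_{ijka}&=\ep\big(\nabla_i(A_a)_{jk}-\nabla_j(A_a)_{ik}\big)+O(\ep^2)=O(\ep^2),\\
\Rm_{ijab}&=O(\ep^2),\\
\Rm_{iajb}&=\ep^2M_{iajb}+O(\ep^3),\\
\Rm_{iabd}&=O(\ep^3),\\
\Rm_{abde}&=\ep^2\Rm^h_{abde}+O(\ep^3),
\end{align*}
for a tensor $M$ that is independent of $\ep$ and continuous in $z$. The second line uses the Codazzi condition. The fifth holds because the $\ep^2$-term of $G_{ai}$ is linear in $y$, while that of $G_{ab}$ is a function of $x$ plus a function of $y$.

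Let $u=\partial/\partial t^a$ and $v=\partial/\partial x^i$. Since $F_{aa}=0$ and $\frac12\ddot g=g(\dot A+2A^2)$,
\[
M_{iaia}=-\partial_i^2c_{aa}-\tfrac12\ddot g(v,v)+|A_uv|^2=-g(\Theta_uv,v).
\]
The normal coordinates were arbitrary. So, regarding $M$ as a quadratic form on mixed bivectors, we have $M(v\wedge u)=-g(\Theta_uv,v)$ for all vertical $v$ and horizontal $u$.

Represent a 2-plane at $z$ by a decomposable bivector $\tau$ of unit Euclidean norm in the coordinates $(x,y)$. Write $\tau=\tau_0+\tau_1+\tau_2$, where $\tau_n$ has $n$ horizontal indices. If $K_g<0$ is the curvature of the fiber, then
\begin{equation}\label{eq-plane}
\Rm(\tau,\tau)=K_g|\tau_0|^2+O(\ep^2|\tau_0|)+\ep^2\big(M(\tau_1)+\Rm^h(\tau_2,\tau_2)\big)+O(\ep^3).
\end{equation}
Suppose that (1) fails. Then there are sequences $\ep\to0$, $z$ and $\tau$ with $\Rm(\tau,\tau)\geq0$. By cocompactness we may assume that $z$ and $\tau$ converge, and \eqref{eq-plane} forces $\tau_0\to0$. So the limiting plane contains a horizontal vector $u\neq0$, and the limit of $\tau$ has the form $(v+u')\wedge u$ with $v$ vertical and $u'$ horizontal. Discard the negative first term of \eqref{eq-plane}, divide by $\ep^2$, and pass to the limit. This gives
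\[
0\leq-g(\Theta_uv,v)+\Rm^h(u'\wedge u,u'\wedge u).
\]
Both terms on the right are non-positive, and one is negative because $(v+u')\wedge u\neq0$. This contradiction proves (1).

For (2), we have $U\circ\Pi=U(\ep y)$. By \eqref{eq-christoffel}, its Hessian at the origin is
\[
\ep^2\big(\Hess U\oplus A_{\nabla U}\big)+O(\ep^3)
\]
with respect to the horizontal and vertical splitting. This is positive definite on $Z'$ for small $\ep$.
\end{proof}

\subsection{The universal curve over the core}\label{sec-total}
We return to the universal curve $\Pi:\VV\to\TT$, with $h$, $g$, $A_u$ and $c_u$ as in Section~\ref{sec-wp}. Lemma~\ref{lem-riccati} says that $\Theta_u=c_u\Id$, so Proposition~\ref{prop-stretch} already gives negative curvature over the core. It remains to make the boundary convex.

\begin{theorem}\label{thm-curv}
Let $Q<\Mod(S)$ be convex cocompact, and let $\CC_r$ be as in Theorem~\ref{thm-core}. For $r<1$ close enough to $1$, the manifold $Z=\Pi^{-1}(\CC_r)$ carries a $Q$-invariant metric of negative sectional curvature for which $\partial Z$ is strictly convex.
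\end{theorem}

\begin{proof}
Since $c_u>0$ for $u\neq0$ and $\CC_1/Q$ is compact, there exists $\kappa>0$ such that $a_u^2\leq\kappa c_u$ at all points over $\CC_1$. On $W=\{X\in\Omega:U(X)<1\}$, define
\[
\phi=-\frac1{2\kappa}\log(1-U).
\]
As $U$ is convex,
\begin{equation}\label{eq-phi}
\Hess\phi\geq\frac{dU\otimes dU}{2\kappa(1-U)^2}=2\kappa\,d\phi\otimes d\phi .
\end{equation}
Keep the connection on $\Pi^{-1}(W)$, and replace $g$ and $c_u$ by $\bar g=e^{2\phi}g$ and $\bar c_u=e^{2\phi}c_u$. The factor $e^{2\phi}$ is constant on each fiber. So the fibers remain negatively curved, their Levi-Civita connections do not change, and the Hessian endomorphism of $\bar c_u$ for $\bar g$ is that of $c_u$ for $g$. The field
\[
\bar A_u=A_u+d\phi(u)\,\Id
\]
is Codazzi. By Lemma~\ref{lem-riccati},
\[
\bar\Theta_u=\big(c_u+\Hess\phi(u,u)+d\phi(u)^2\big)\Id+2\,d\phi(u)A_u .
\]
The eigenvalues of $A_u$ are $\pm a_u$, and \eqref{eq-phi} gives
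\[
2|d\phi(u)|\,a_u\leq\frac{a_u^2}{2\kappa}+2\kappa\,d\phi(u)^2\leq\frac{c_u}2+\Hess\phi(u,u).
\]
Hence $\bar\Theta_u\geq\frac12c_u\Id$, which is positive definite for $u\neq0$.

Over $\partial\CC_r$ we have
\[
\bar A_{\nabla U}=A_{\nabla U}+\frac{\|\nabla U\|^2}{2\kappa(1-r)}\,\Id .
\]
Over the cocompact set $\{1/2\leq U\leq1\}$, the field $A_{\nabla U}$ is bounded and $\|\nabla U\|$ is bounded away from zero. So we can fix $r\in(1/2,1)$ such that $\bar A_{\nabla U}$ is positive definite on $\partial Z$. The Hessian of $U$ is positive definite on $\partial\CC_r$ by Theorem~\ref{thm-core}.

Now apply Proposition~\ref{prop-stretch} to $\bar g$ and $\bar c$, with $Z'=\partial Z$. For small $\ep$, the metric
\[
\ep^{-2}\|u\|^2+(1-U)^{-1/\kappa}\big(2c_u+g(v,v)\big)
\]
has negative curvature on $Z$. Its Hessian of $U\circ\Pi$ is positive definite along $\partial Z$, so $\partial Z$ is strictly convex.
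\end{proof}

\begin{theorem}\label{thm-main}
For an extension \eqref{eq-ses}, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is hyperbolic,
\item the monodromy has finite kernel and convex cocompact image,
\item $\Gamma$ has a negatively curved model of dimension $6\mathsf g-4$,
\item $\Gamma$ acts properly and cocompactly by isometries on a proper CAT$(-1)$ space.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Theorem~\ref{thm-fm}, and $(3)\Rightarrow(4)\Rightarrow(1)$ are standard \cite{bh}.

Assume (2), and let $\bar Q$ be the image of the monodromy. Then $\Gamma$ surjects onto $\Gamma_{\bar Q}$ with finite kernel, so it suffices to find a model for $\Gamma_{\bar Q}$. Let $Z=\Pi^{-1}(\CC_r)$ be given by Theorem~\ref{thm-curv} for $\bar Q$. It has dimension $(6\mathsf g-6)+2$. The group $\bar Q$ acts on $Z$ properly and cocompactly by isometries. So $Z$ is complete, and after rescaling its curvature is at most $-1$.

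Since $\CC_r$ is convex, it is contractible, and $\pi_1(Z)=H$. The lifts of the elements of $\bar Q$ to the universal cover $\til Z$ form an extension of $\bar Q$ by $H$, whose monodromy is the inclusion $\bar Q<\Mod(S)$. This group is therefore $\Gamma_{\bar Q}$, and $\til Z$ is a negatively curved model for it.
\end{proof}

The implication $(2)\Rightarrow(1)$ is due to Farb-Mosher \cite{fm} for free $Q$ and to Hamenst\"adt \cite{hamen} in general. The argument above gives another proof of it.

\begin{rmk}\label{rmk-circle}
A pseudo-Anosov mapping class preserves a Weil-Petersson geodesic line \cite{dw}. Taking this line as the base $W$ in Proposition~\ref{prop-stretch} puts a negatively curved metric on the mapping torus itself. This is weaker than Thurston's theorem, but the argument uses no Kleinian groups.
\end{rmk}

\subsection{Questions}
For a general $Q$ we had to thicken the base, and the dimension of our model grows with the genus.

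\begin{qn}\label{qn-dim}
Let $E$ be an $S$-bundle over a finite graph, or over a closed surface of genus at least two, with $\pi_1(E)$ hyperbolic. Does $E$ itself carry a locally CAT$(-1)$ metric?
\end{qn}

Our proof depends on Lemma~\ref{lem-riccati}, for which we know no analog on Outer space.

\begin{qn}\label{qn-free}
Is every hyperbolic extension of a finitely generated free group by a finitely generated free group CAT$(-1)$?
\end{qn}

\end{document}
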